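\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\cX}{\mathcal X}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\sd}{\triangle}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Optimality of balls for Riesz means]{Proof of the optimality of balls for Riesz means of order greater than two at high energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sets of given volume that maximize a Riesz mean of the Dirichlet eigenvalues are expected to approach a ball as the energy cut-off grows. This has been shown under convexity assumptions. We prove that for every order $\gamma>2$, in every dimension and among all open sets, the maximizer is exactly a ball once the cut-off is large. For every $\gamma<2$ this statement is false. The proof weighs a quadratic gain at the scale of the wavelength against quadratic losses on all larger dyadic scales.
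\end{abstract}

\maketitle

\section{Introduction and main result}

We consider a shape optimization problem that was posed by Larson \cite{La} and studied in a series of papers by Frank and Larson \cite{FL1,FL2,FL3,FL4}. Let $\Om\subset\R^d$, $d\ge2$, be open and of finite measure, and let $H_\Om$ be its Dirichlet Laplacian, with eigenvalues $\lambda_j(\Om)$. The Riesz mean of order $\gamma>0$ with cut-off $\lambda$ is
$$
\Tr(H_\Om-\lambda)_-^\gamma=\sum_j(\lambda-\lambda_j(\Om))_+^\gamma\,,
$$
and the problem is to maximize it when $|\Om|$ is prescribed.

For a fixed bounded Lipschitz set one has, as $\lambda\to\infty$,
\begin{equation}\label{weyl}
\Tr(H_\Om-\lambda)_-^\gamma=L_{\gamma,d}|\Om|\lambda^{\gamma+\frac d2}-\tfrac14L_{\gamma,d-1}|\partial\Om|\lambda^{\gamma+\frac{d-1}2}+o(\lambda^{\gamma+\frac{d-1}2})\,,
\end{equation}
where $L_{\gamma,d}=(2\pi)^{-d}\int_{\R^d}(1-|p|^2)_+^\gamma\,dp$; see \cite[Thm.~1.1]{FL2}. Together with the isoperimetric inequality this leads to the conjecture that maximizers converge to a ball. The obstacle is that \eqref{weyl} is far from uniform in $\Om$.

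Let $\Om^*$ be a ball of measure $|\Om|$ and let $A[\Om]=|\Om|^{-1}\inf_a|\Om\sd(\Om^*+a)|$. We shall prove the following.

\begin{theorem}\label{main}
Let $d\ge2$ and $\gamma>2$. There are $\Lambda_{d,\gamma}<\infty$ and $c_{d,\gamma}>0$ such that, for every open set $\Om\subset\R^d$ of finite measure and every $\lambda\ge\Lambda_{d,\gamma}|\Om|^{-2/d}$,
$$
\Tr(H_\Om-\lambda)_-^\gamma\le\Tr(H_{\Om^*}-\lambda)_-^\gamma-c_{d,\gamma}\,|\Om|^{\frac{d-1}d}\lambda^{\gamma+\frac{d-1}2}A[\Om]^2\,.
$$
The two traces are equal only if $\Om$ is a ball up to a set of capacity zero.
\end{theorem}

\begin{remarks}
(1) Convergence to a ball is proved in \cite{La,FL1,FL3} among convex sets and in \cite{FL4} among disjoint unions of convex sets, for ranges of exponents larger than ours. For arbitrary open sets it is stated as an open question in \cite{FL4}. For $\gamma>2$, Theorem \ref{main} answers this question and replaces convergence by equality.\\
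(2) The number $2$ cannot be lowered. If $0<\gamma<2$, there are arbitrarily large $\lambda$ at which an ellipsoid does better than the ball; see Remark \ref{failure}. We do not decide the case $\gamma=2$, and we make no claim about convergence for $\gamma\le2$.\\
(3) Applying \eqref{weyl} to $\Om^*$, one obtains a two-term improvement of the Berezin--Li--Yau inequality \cite{Be,LY}. It holds uniformly for all open sets, and both of its constants are optimal.\\
(4) We use neither the existence nor the regularity of maximizers. We have not tried to compute $\Lambda_{d,\gamma}$.
\end{remarks}

The plan of the proof comes from the work of Frank and Lieb \cite{FrLi} on a flocking model, which builds on that of Christ \cite{Ch}. They split their functional into a dominant part, which gains quadratically when a set is replaced by a ball, and a part with a small coupling constant, which loses at most quadratically. To make the two distances comparable they use competitors from which the parts far from the sphere have been removed, and they keep account of dyadic scales.

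A Riesz mean does not come with such a splitting. We produce one by decomposing $(\lambda-E)_+^\gamma$ according to the distance $T$, in wavelengths, that a wave may travel. The bounded distances form the dominant part. Rearrangement is not available for it, since Luttinger's inequality \cite{Lu} covers only completely monotone functions of $H_\Om$. Its role is taken by a quantitative and localized form of the inequality of Laptev and Weidl \cite{LW} (Propositions \ref{flat} and \ref{local}). The piece with distance $T$ has coupling constant $T^{-\gamma}$. We show that the corresponding loss is at most $T^{2+\eps}$ times the gain (Proposition \ref{loss}), and this is where $\gamma>2$ is essential. The competitor used there is close to a Lipschitz graph over the sphere.

There are related results for other functionals. Kn\"upfer and Muratov \cite{KM} proved that small liquid drops are round. Bucur, Lamboley, Nahon and Prunier \cite{BLNP} proved that the ball remains optimal for small spectral perturbations of $\lambda_1$. Both papers use regularity theory, and the constants in \cite{BLNP} grow with the index of the eigenvalues involved. Sums of eigenvalues near the ball are studied in \cite{Ba}.

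Several of our tools are borrowed. Comparison with the leaves of a foliation is the classical method of calibrations; see \cite{FJ,Ca} for local and nonlocal perimeters. We also use the second order trace formula of Koplienko \cite{Ko}, Lipschitz truncation as in \cite{AF}, Rellich's identity for spectral clusters as in \cite{BH}, and the second variation of the perimeter as in \cite{Fu}.

Section 2 contains the quadratic estimates. Theorem \ref{main} is proved in Section 3, in a preliminary step and three further steps.

\medskip

By scaling we take $\lambda=1$ and put $f(E)=(1-E)_+^\gamma$. For a function $g$ on $[0,\infty)$ let
\begin{gather*}
F_g(\Om,\chi)=\Tr\chi\,g(H_\Om)\,,\qquad F_g(\Om)=F_g(\Om,1)\,,\qquad J_g(\Om)=P_g|\Om|-F_g(\Om)\,,\\
P_g=(2\pi)^{-d}\int_{\R^d}g(|p|^2)\,dp\,,\qquad\sigma_g=\tfrac14(2\pi)^{1-d}\int_{\R^{d-1}}g(|p|^2)\,dp\,.
\end{gather*}
We say that a Schwartz function $g$ has \emph{range} $M\ge1$ if the Fourier transform of $\kappa\mapsto g(\kappa^2)$ is supported in $[-M,M]$. By finite speed of propagation, $g(H_\Om)(x,x)$ then depends only on $\Om\cap B_M(x)$. A Littlewood--Paley decomposition in $\kappa$ gives $g=\sum_Mg_M$, $M=1,2,4,\dots$, where $g_M$ has range $M$. If $g$ is Schwartz, the seminorms of $g_M$ decay faster than any power of $M$.

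We write $\|g\|$ for a Schwartz seminorm of sufficiently high order and $k$ for a sufficiently large integer, both depending only on $d$. Constants denoted by $c,C$ or hidden in $\lesssim$ depend only on $d$ and $\gamma$, unless a subscript says otherwise. By $Q^+$ we denote a neighborhood of $Q$ of fixed radius, which may grow from line to line.

\section{Quadratic estimates}

\subsection{The excess}

A \emph{profile} is a smooth function $\delta$ which is bounded together with its derivatives and satisfies $|\delta|+|\nabla\delta|\ge c$. These bounds will be uniform for all profiles that occur. With $V=\{\delta>0\}$ we set
$$
X_\rho(\delta,\xi)=\inf_{0\le u\in H^1_0(\Om)}\|u-\delta\|^2_{H^1(\Om\cap B_\rho(\xi))}+\int_{B_\rho(\xi)\cap(\Om\sd V)}|\delta|\,dx
$$
and $X=X_1$. This quantity is quadratic in a smooth displacement of $\partial V$, and it also sees holes of small measure.

The following properties are immediate for fixed $\rho$. Multiplying $\delta$ by a positive function that is bounded and Lipschitz together with its inverse changes $X_\rho$ by a bounded factor. Moreover,
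\begin{equation}\label{Xprop}
|B_\rho(\xi)\cap(\Om\sd V)|^2\lesssim X_\rho(\delta,\xi)\lesssim1\,,\qquad
X_\rho(\delta',\xi)\lesssim X_\rho(\delta,\xi)+\|\delta-\delta'\|^2_{C^1(B_\rho(\xi))}\,.
\end{equation}
Finally, by a partition of unity, $X_\rho(\delta,\xi)\lesssim\int_{B_{\rho+1}(\xi)}X_{1/2}(\delta,\xi')\,d\xi'$.

A \emph{height function} is a smooth function $n$ with $|\nabla n|\sim1$ and bounded higher derivatives. For $h\in[-\infty,\infty]$ we put $V_h=\{n<h\}$ and $\delta_h=\tanh(h-n)$, and we define
$$
X^n(\xi)=\min_hX(\delta_h,\xi)\,,\qquad X^0(\xi)=\min\{X(1,\xi),X(-1,\xi)\}\,.
$$
Thus $X^n(\xi)\le X^0(\xi)\le2|\Om\cap B_1(\xi)|$. A \emph{box} of size $\rho\ge1$ is a set $D\times I$ in bi-Lipschitz coordinates whose last component is $n$ and in which Lebesgue measure has the form $\varpi\otimes dn$. Here $D$ is a ball or a cube and $I$ an interval, both of size comparable to $\rho$.

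\begin{lemma}\label{poincare}
Let $Q$ be a box of size $\rho$ and let $h\in\bar I$ satisfy $|Q\cap V_h|=|Q\cap\Om|$. Then
\begin{equation}\label{poin}
\int_{Q\cap(\Om\sd V_h)}|n-h|\lesssim\rho^2\int_{Q^+}X^n\,,\qquad
\min\{|Q\cap\Om|,|Q\setminus\Om|\}\lesssim\rho\int_{Q^+}X^0\,.
\end{equation}
Moreover, for all $h\in[-\infty,\infty]$ and all $\xi$,
\begin{equation}\label{upgrade}
X_{1/2}(\delta_h,\xi)\lesssim X^n(\xi)+\int_{B_1(\xi)\cap(\Om\sd V_h)}|\delta_h|\,.
\end{equation}
\end{lemma}

\begin{proof}
Call $(x,y)$ \emph{inverted} if $x\in\Om$, $y\notin\Om$ and $n(y)<n(x)$. Fix any $h'$. For an inverted pair, either both points lie in $\Om\sd V_{h'}$, or one of them does and the height of the other lies between its height and $h'$. So the inverted pairs in $B_1(\xi)$ have measure $\lesssim X^n(\xi)$.

Next, divide the coordinate segment joining an inverted pair in $Q$ into $j\sim\rho$ equal steps of length at most $1/2$. One of the steps is inverted, and the map from the pair to a given step has Jacobian $j^{-d}$. Hence the inverted pairs in $Q$ have measure at most $C\rho^{d+1}$ times that of the inverted pairs at distance at most $1/2$.

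Now use $|Q\cap\Om\setminus V_h|=|Q\cap V_h\setminus\Om|$. It shows that every $x\in Q\cap(\Om\sd V_h)$ belongs to an inverted pair with a set of partners in $Q$ of measure at least $\varpi(D)|n(x)-h|$. Therefore, for any finite measure $\varpi$,
\begin{equation}\label{pairs}
\varpi(D)\int_{Q\cap(\Om\sd V_h)}|n-h|\le2\,|\{\text{inverted pairs in }Q\}|\,.
\end{equation}
This gives the first bound in \eqref{poin}. The second follows from the same subdivision, applied to all pairs with $x\in\Om$, $y\notin\Om$.

Let $Z$ be the right side of \eqref{upgrade} and let $h'$ be optimal for $X^n(\xi)$. Then $|B_1(\xi)\cap(V_h\sd V_{h'})|^2\lesssim Z$. If $\partial V_h$ or $\partial V_{h'}$ meets $B_{3/4}(\xi)$, this yields $\min\{|h-h'|,1\}^2\lesssim Z$, and we use \eqref{Xprop}. Otherwise $\delta_h$ and $\delta_{h'}$ are bounded away from zero on $B_{1/2}(\xi)$. In that case either they have the same sign or $Z\gtrsim1$, and \eqref{upgrade} follows again.
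\end{proof}

We shall use the following consequences freely. For every box there is an $h$ with
\begin{equation}\label{oneh}
\int_QX(\delta_h,\xi)\,d\xi\lesssim\rho^2\int_{Q^+}X^n\,.
\end{equation}
If the radius $1$ in $X^n$ or $X^0$ is replaced by another fixed radius, the new quantity is bounded by a local integral of the old one. Finally, $X^0$ is bounded by a local integral of $X^n+X^{-n}$, because almost every pair with $x\in\Om$, $y\notin\Om$ is inverted for $n$ or for $-n$.

\begin{lemma}\label{column}
Let $Q=D\times I$, where $D$ has fixed size and $I$ has any length, and let $e=\int_{Q^+}X^n$. Then $\int_QX^0\lesssim1+e$. If $e$ is sufficiently small, there is an $h$ with $\int_QX(\delta_h,\xi)\,d\xi\lesssim e$.
\end{lemma}

\begin{proof}
After enlarging $D$, apply Lemma \ref{poincare} to the boxes $Q_j=D\times(j-3,j+3)$, and let $h_j$ be the resulting heights. Call $j$ good if $e_j=\int_{Q_j^+}X^n$ is below a small constant. At most $Ce$ indices are not good.

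If $j$ and $j+1$ are good and $h_j\le j+2$, then comparison on $Q_j\cap Q_{j+1}$ gives $h_{j+1}\le\max\{h_j,j-2\}+\frac1{10}$. A run of good indices therefore consists of indices with $h_j>j+2$, then at most six others, and then indices with $h_j<j-2$. By \eqref{upgrade}, away from a bounded number of indices around the transition and the ends of the run, the integral of $X(1,\cdot)$, respectively $X(-1,\cdot)$, is $\lesssim\sum e_j$. This proves the first claim. If all indices are good, we apply \eqref{oneh} to one box of bounded size around the transition and obtain the second.
\end{proof}

For $n=x_d$ we need a way of making a set periodic. Given a cube $Q=D\times(a,b)$, let $\Om^Q$ be obtained from the part of $(\Om\cap V_b)\cup V_a$ over $\bar D$ by repeated reflection in the lateral faces. Let $\hat\xi\in\bar D\times\R$ be the reflected image of $\xi$, and let $\hat h$ be the point of $[a,b]$ nearest to $h$. Then
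\begin{equation}\label{fold}
X(\delta_{\hat h},\xi;\Om^Q)\lesssim X(\delta_h,\hat\xi;\Om)\,,
\end{equation}
and the left side vanishes unless $a-1<\xi_d<b+1$. To see this, replace $u$ by $\max\{\min\{u,(\delta_b)_+\},(\delta_a)_+\}$ and reflect. The order of $u$ and $\delta_b$ differs from that of $\delta_h$ and $\delta_b$ only where $|\delta_h-\delta_b|\le|u-\delta_h|$, and $|\nabla(\delta_h-\delta_b)|\le2|\delta_h-\delta_b|$. The same holds with $a$ in place of $b$.

\subsection{Expansions around a smooth set}

We work on $\R^d$ or on a flat cylinder $\mathbb T^{d-1}\times\R$ of period at least one. Let $\mathsf a$ be a complex symmetric matrix function with $\|\mathsf a-1\|_{C^{k+2}}\le1/2$. Let $A_\Om$ be the inverse of $1-\nabla\cdot\mathsf a\nabla$ with Dirichlet conditions in $\Om$, extended by zero. We put $S_\Om=A_\Om^m$, where $m$ is a large even integer depending only on $d$. Schatten norms are denoted by $\|\cdot\|_{\mathfrak S_p}$.

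\begin{lemma}\label{expansion}
Let $\Om$ and $V=\{\delta>0\}$ have finite measure, and let $\cX=\int X(\delta,\xi)\,d\xi$. Then $\|S_\Om-S_V\|^2_{\mathfrak S_2}\lesssim\cX$. If $K,K'$ are operators of norm at most one from $L^2$ to $\mathcal H=H^k(V)\oplus H^k(\bar V^c)$, then
\begin{equation}\label{lin}
\Tr K'^{\,t}(S_\Om-S_V)K=\int(\1_\Om-\1_V)\,q\,dx+O(\cX)\,.
\end{equation}
Here $q$ is independent of $\Om$, bilinear in $(K,K')$ and holomorphic in $\mathsf a$, and $\|q\|_{C^1}\lesssim1$.
\end{lemma}

\begin{proof}
Put $[v]^2=\int\|v\|^2_{C^2(B_2(\xi)\setminus\partial V)}X(\delta,\xi)\,d\xi$. Since $k$ is large, the restriction from $\mathcal H$ to $C^2(B_2(\xi)\setminus\partial V)$ factors through a Hilbert--Schmidt operator. Hence, for every orthonormal basis $(v_j)$ of $L^2$,
\begin{equation}\label{hs}
\sum_j[Kv_j]^2\lesssim\|K\|_{L^2\to\mathcal H}^2\,\cX\,.
\end{equation}

For $v\in\mathcal H$ let $\psi\in H^{k+2}$ be the continuation of $A_Vv|_V$ by a fixed linear extension operator. Let $w=v-(1-\nabla\cdot\mathsf a\nabla)\psi$, which vanishes in $V$. The local Lipschitz norms of $\psi/\delta$ are bounded by the local $C^2$ norms of $\psi$. Multiplying the functions in the definition of $X$ by $\psi/\delta$ and gluing them, we find $z_0\in H^1_0(\Om)$ with $\|z_0-\psi\|_{H^1(\Om)}\lesssim[\psi]$.

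We claim that for all $z\in H^1_0(\Om)$, and with any smooth function in the role of $\psi$,
\begin{equation}\label{line}
\int|wz|\lesssim[w]\left([\psi]+\|z-\psi\|_{H^1(\Om)}\right).
\end{equation}
Indeed, cover $V^c$ locally by families of segments $\Gamma\subset V^c$ of fixed length, which near $\partial V$ are transversal to it. The number $\ell=|\Gamma\cap\Om|$ satisfies $\ell^2\lesssim\int_{\Gamma\cap\Om}|\delta|$. Since $z$ vanishes outside $\Om$,
$$
\int_\Gamma|z|\lesssim\ell\int_{\Gamma\cap\Om}(|z|+|\nabla z|)\lesssim\ell\left(\ell\|\psi\|_{C^1(\Gamma)}+\big\||z-\psi|+|\nabla(z-\psi)|\big\|_{L^2(\Gamma\cap\Om)}\right).
$$
Integration over the segments and the Schwarz inequality give \eqref{line}.

Let $u=A_\Om v$ and $\mathcal Q_\Om(y,z)=\int_\Om(\mathsf a\nabla y\cdot\nabla z+yz)$. Then $\mathcal Q_\Om(u-\psi,z)=\int wz$ for $z\in H^1_0(\Om)$. Take $z=\overline{u-z_0}$ and use \eqref{line} with $\psi=0$. This gives $\|u-\psi\|_{H^1(\Om)}\lesssim[\psi]+[w]$. In particular, $Y=A_\Om-A_V$ satisfies $\|Yv\|_2\lesssim[\psi]+[w]$. For a second function $v'$ one computes
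$$
\int v'Yv=\mathcal Q_\Om(\psi',\psi)-\mathcal Q_V(\psi',\psi)-\mathcal Q_\Om(u'-\psi',u-\psi)+\int(wu'+w'u)\,.
$$
By \eqref{line}, the last two terms are $O\big(([\psi]+[w])([\psi']+[w'])\big)$. Summing over a basis with \eqref{hs}, we obtain $\|YK\|_{\mathfrak S_2}^2\lesssim\cX$, as well as \eqref{lin} with $Y$ in place of $S_\Om-S_V$.

Let $K_\eps$ be the projection onto frequencies below $1/\eps$. Then $\|YK_\eps\|_{\mathfrak S_2}^2\lesssim\eps^{-2k}\cX$. Also $\|Y(1-K_\eps)\|\lesssim\eps$, because $Y$ is bounded from $H^{-1}$ to $L^2$. So $Y$ has at most $C\eps^{-2k-2}\cX$ singular values above $C\eps$, and $\|Y\|_{\mathfrak S_p}^p\lesssim\cX$ for $p=2k+3$.

Finally, expand $(A_V+Y)^m-A_V^m$ into words. A word with at least $p$ letters $Y$ is bounded and has trace norm $\lesssim\cX$. Every other word contains $YA_V^k$ or its transpose, if $m$ is large. This proves the Hilbert--Schmidt bound. In \eqref{lin}, a word with one letter $Y$ is covered by the formula for $Y$, since $A_V$ is bounded on $\mathcal H$. A word with at least two letters $Y$ contributes at most $C\|YA_V^iK'\|_{\mathfrak S_2}\|YA_V^jK\|_{\mathfrak S_2}\lesssim\cX$.
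\end{proof}

In the next lemma $n=x_d$, the matrix $\mathsf a$ is real and close to $1$ in $C^{k+3}$, and $F^{\mathsf a}_g$ is defined with $-\nabla\cdot\mathsf a\nabla$ in place of $-\Delta$.

\begin{lemma}\label{calibration}
Let $g$ have range $M$ and let $\chi\in C_c^\infty(B_1(\xi))$. There is a function $q^{\mathsf a}_\chi$, linear in $\chi$, such that
$$
E^{\mathsf a}(\chi)=\int_\Om q^{\mathsf a}_\chi\,dx-F^{\mathsf a}_g(\Om,\chi)
$$
vanishes when $\Om$ is one of the sets $V_h$ and satisfies, for every open $\Om$,
$$
|E^1(\chi)|+\frac{|E^{\mathsf a}(\chi)-E^1(\chi)|}{\|\mathsf a-1\|_{C^{k+3}}}\lesssim M^2\|g\|\,\|\chi\|_{C^{k+1}}\int_{B_{CM}(\xi)}X^n\,.
$$
The number $q_\chi^{\mathsf a}(x)$ is the density at $x$ of the first variation of $F_g^{\mathsf a}(\cdot,\chi)$ at the set $V_{x_d}$. It depends only on the restrictions of $\mathsf a$ and $\chi$ to $B_{CM}(x)$, and it depends smoothly on them.
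\end{lemma}

\begin{proof}
Let $Q$ be a cube of side $CM$ centered at $\xi$. By finite speed of propagation we may replace $\Om$ by $\Om^Q$, regard this set as a subset of a cylinder, and truncate all sets far below $Q$. We may also cut off $\mathsf a-1$ near $\partial Q$. By \eqref{oneh} and \eqref{fold} there is a $V=V_h$ for which $\cX\lesssim M^2\int_{Q^+}X^n$.

Write $g(E)=\int_\R\hat g(\tau)\,\phi_\tau((1+E)^{-m})\,d\tau$ with $\phi_\tau(t)=t^2e^{i\tau t}$ and rapidly decaying $\hat g$. For fixed $\tau$ we allow $\mathsf a$ to have an imaginary part of size $c(1+|\tau|)^{-1}$. Then $e^{it\tau S_\Om}$ and $e^{it\tau S_V}$ remain bounded for $0\le t\le1$.

Expand $\Tr\chi(\phi_\tau(S_\Om)-\phi_\tau(S_V))$ by Duhamel's formula. The terms containing $S_\Om-S_V$ at least twice are $O((1+\tau^2)\cX)$. By cyclicity, the linear terms have the form \eqref{lin}, where each of $K,K'$ is $S_V^{1/2}$ or $\chi S_V^{1/2}$ times a bounded operator. All terms are holomorphic in $\mathsf a$, so each derivative in $\mathsf a$ costs a factor $1+|\tau|$. Integrating over $\tau$, we find for real $\mathsf a$ that
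\begin{equation}\label{exph}
F_g^{\mathsf a}(\Om,\chi)-F_g^{\mathsf a}(V_h,\chi)=\int(\1_\Om-\1_{V_h})\,q^{(h)}+O(\|g\|\,\|\chi\|_{C^k}\cX)\,,
\end{equation}
with $q^{(h)}$ bounded in $C^1$. The same bounds hold for all derivatives with respect to $\mathsf a$.

For smooth perturbations of $V_h$ the error is quadratic. Hence $q^{(h)}$ restricted to $\partial V_h$ is the first variation, and it has the stated locality. Put $q^{\mathsf a}_\chi(x)=q^{(x_d)}(x)$. Integrating the first variation gives $F_g^{\mathsf a}(V_h,\chi)=\int_{V_h}q^{\mathsf a}_\chi$.

A translation of $x$ amounts to a translation of $\mathsf a$ and $\chi$. Therefore $q_\chi^{\mathsf a}$ and its derivative in $\mathsf a$ are Lipschitz in $x$. So $q^{\mathsf a}_\chi-q^{(h)}$ and its derivative in $\mathsf a$ are $O(|\delta_h|)$, and we may replace $q^{(h)}$ by $q^{\mathsf a}_\chi$ in \eqref{exph}.
\end{proof}

We extend $q_\chi$ and $E(\chi)$ to general $\chi$ by linearity. For a general height function $n$ we define $q_\chi^n(x)$ as the first variation at $V_{n(x)}$, and we define $E^n(\chi)$ accordingly.

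For $n=e\cdot x$ with a unit vector $e$, Taylor's formula and the symmetry about the axis $e$ give
\begin{equation}\label{qflat}
q^n_\chi(x)=P_g\chi(x)-\sigma_g\,e\cdot\nabla\chi(x)+O_g\big(\|\nabla^2\chi\|_{C^{k}(B_{CM}(x))}\big)\,.
\end{equation}
The two coefficients are identified from $F_g(V_h,\chi)=\int_{V_h}q^n_\chi$ and the explicit kernel in a half-space.

In particular $q^n_1=P_g$, so $J_g(\Om)=E^n(1)$. Summing Lemma \ref{calibration} over a partition of unity and over the pieces $g_M$, we obtain
\begin{equation}\label{Jsmooth}
|J_g(\Om)|\lesssim\|g\|\int_{\R^d}X^0
\end{equation}
for every $g$ with finite seminorm.

\subsection{The gain at a flat wall}

Let $n=x_d$. Let $\Om$ be periodic in $(x_1,\dots,x_{d-1})$ with period cell $\mathcal C=D\times\R$, and assume that $V_a\subset\Om\subset V_b$. We set
$$
\mathcal E_g(\Om)=P_g\,|\mathcal C\cap\Om\setminus V_a|+\int_{\mathcal C}\big(g(H_{V_a})(x,x)-g(H_\Om)(x,x)\big)\,dx\,.
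$$
Fix a radial $\eta\in C_c^\infty(B_1)$ with integral one, and let $\eta_\xi=\eta(\cdot-\xi)$. If $g$ has finite range, then $\mathcal E_g=\int_{\mathcal C}E^n(\eta_\xi)\,d\xi$. As in \eqref{Jsmooth}, it follows that for all Schwartz functions $g$
\begin{equation}\label{flatupper}
|\mathcal E_g(\Om)|\lesssim\|g\|\int_{\mathcal C}X^n\,.
\end{equation}

\begin{proposition}\label{flat}
Let $g$ be a Schwartz function with $g'''\le0$ on $[0,\infty)$ and $g'''\le-1$ on $[0,\frac12]$. Then $\mathcal E_g(\Om)\ge c\int_{\mathcal C}X^n$, where $c>0$ depends only on $d$.
\end{proposition}

\begin{proof}
\emph{Positivity.} We first show that $g'''\le0$ implies $\mathcal E_g\ge0$. The inequality of Laptev and Weidl \cite[Thm.~3.1]{LW}, in the form used in \cite{GLW}, states the following. If $O$ is a bounded open set with vertical sections $O_y$, and $\gamma'\ge3/2$, then
$$
\Tr(H_O-\mu)_-^{\gamma'}\le L_{\gamma',d-1}\int_{\R^{d-1}}\Tr(H_{O_y}-\mu)_-^{\gamma'+\frac{d-1}2}\,dy\,.
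$$
Since $g(E)=-\frac12\int g'''(\mu)(\mu-E)_+^2\,d\mu$, this gives $F_g(O)\le\int\Tr\tilde g(H_{O_y})\,dy$ with the non-increasing function $\tilde g(E)=(2\pi)^{1-d}\int g(E+|p|^2)\,dp$. An interval of length $\ell$ contributes $\sum_{j\ge1}\tilde g(\pi^2j^2/\ell^2)$. This is at most $P_g\ell$, and it equals $P_g\ell-2\sigma_g+o(1)$ as $\ell\to\infty$.

Let $O$ be the part of $\Om\cap\{x_d>-\sqrt N\}$ lying over a cube made of $N^{d-1}$ periods. We have shown that
$$
F_g(O)\le P_g|O|-N^{d-1}(2\sigma_g|D|+o(1))\,.
$$
On the other hand, by locality,
$$
F_g(O)=P_g|O|-N^{d-1}(2\sigma_g|D|+\mathcal E_g+o(1))\,.
$$
Hence $\mathcal E_g\ge0$.

\emph{A special function.} Next we prove the lower bound for $g_0(E)=e^{-E}/(1+E)=\int_1^\infty e^{1-t}e^{-tE}\,dt$. Let $\mathsf m_t$ be the measure on rooted Brownian loops of duration $t$, so that the loops in $O$ have mass $\Tr e^{-tH_O}$. Put $\mathsf m=\int_1^\infty e^{1-t}\mathsf m_t\,dt$. The \emph{top} of a path is its highest point. By translation invariance the top has density $P_{g_0}$ under $\mathsf m$. Therefore, by periodicity,
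\begin{equation}\label{loops}
\mathcal E_{g_0}=\mathsf m\{\text{root in }\mathcal C,\ \text{top in }\Om,\ \text{loop not contained in }\Om\}\,.
\end{equation}

Let $x_1,x_2$ be the tops of the two halves of a loop. If $(x_1,x_2)$ is inverted, the loop is of the kind counted in \eqref{loops}. We claim that, among loops rooted in $B_1(\xi)$, the law of $(x_1,x_2)$ dominates a multiple of Lebesgue measure on $B_2(\xi+20e_d)^2$.

To see this, take $1\le t\le2$ and smooth functions $0\le\beta_j\le1$, supported inside the $j$-th half of $[0,t]$ and equal to one on an interval $I_j$. Consider the loops in $B_{30}(\xi)$ with $x_1,x_2\in B_1(\xi+20e_d)$ whose height outside $I_1\cup I_2$ is below $\xi_d+9$. They have positive measure. Adding $\beta_1v_1+\beta_2v_2$ with $|v_j|\le3$ moves $x_j$ to $x_j+v_j$, and the Cameron--Martin density is bounded on these loops. Integration over $v_1,v_2$ proves the claim.

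Thus the inverted pairs at distance at most one have measure $\lesssim\mathcal E_{g_0}$ per period. The subdivision in the proof of Lemma \ref{poincare} then gives
\begin{equation}\label{invert}
\iint_{x\in\mathcal C,\ (x,y)\text{ inverted}}e^{-c|x-y|}\,dx\,dy\lesssim\mathcal E_{g_0}\,.
\end{equation}

We now estimate $X^n(\xi)$, taking $\xi=0$ for notation. Fix a smooth bump $v\ge0$ in $B_1(-20e_d)$ and let $\Om'=(\Om\cap V_5)\cup V_{-5}$. With $\mathsf a=1$, put $u=A_{\Om'}v$. For $|h|\le5$ let $\psi_h$ be the odd continuation of $A_{V_h}v$. Then $(1-\Delta)\psi_h=v$ in $V_5$, and therefore
$$
\langle v,A_{\Om'}v\rangle=\|\psi_h\|^2_{H^1(\Om')}-\|u-\psi_h\|^2_{H^1(\Om')}\,.
$$

The left side is the mass of the paths in $\Om'$, when Brownian paths of duration $t$ are weighted with $e^{-t}dt$ and with $v$ at both ends. For this measure the top has density $p(x)=|\partial_d\psi_{x_d}(x)|^2$ in $\{|x_d|<5\}$. Indeed, the joint density of the maximum, its time and the endpoint of a linear Brownian motion is a product of two first passage densities \cite[Sec.~2.8]{KS}, and the horizontal motion is independent of the vertical one.

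Let $Z(\xi)$ be the mass of the paths which have their top in $\Om'$ and leave $\Om'$. We obtain
$$
\|u-\psi_h\|^2_{H^1(\Om')}=Z(\xi)+\int(\1_{\Om'}-\1_{V_h})(|\nabla\psi_h|^2+\psi_h^2-p)\,.
$$
The last bracket is $O(|x_d-h|e^{-c|x'|})$, where $x=(x',x_d)$. In $B_1$ the ratio $\psi_h/\delta_h$ is smooth and positive, and $\Om'=\Om$. Choose $h$ by \eqref{pairs} with $\varpi=e^{-c|x'|}dx'$ and $I=(-5,5)$. Then
$$
X^n(\xi)\lesssim Z(\xi)+\iint_{(x,y)\text{ inverted}}e^{-c|x-\xi|-c|y-\xi|}\,dx\,dy\,.
$$

A path counted in $Z(\xi)$ has its top in $\Om$, at height at least $\xi_d-5$, and it leaves $\Om$. Closing it in unit time inside $B_2(\xi-20e_d)$ produces a loop as in \eqref{loops} and costs a bounded factor. So $\int_{\mathcal C}Z\lesssim\mathcal E_{g_0}$. With \eqref{invert} we conclude that $\int_{\mathcal C}X^n\lesssim\mathcal E_{g_0}$.

\emph{The general case.} By scaling, $\mathcal E_{g_0(t\,\cdot)}\gtrsim t^{-C}\int_{\mathcal C}X^n$ for $t\ge1$. Write $g_0(t\,\cdot)=g_1+g_2$. Here $g_1$ vanishes for $E\ge\frac12$, and $g_1'''$ is $(g_0(t\,\cdot))'''$ times a smooth cut-off that equals one on $[0,\frac14]$. Then $\|g_2\|\lesssim e^{-t/8}$. By \eqref{flatupper}, $\mathcal E_{g_1}\gtrsim\int_{\mathcal C}X^n$ for a fixed large $t$. For small $c$ we have $(g-cg_1)'''\le0$, and so $\mathcal E_g\ge c\,\mathcal E_{g_1}$.
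\end{proof}

We now localize this inequality and allow the wall to bend.

\begin{proposition}\label{local}
Let $g$ have finite range and satisfy $\mathcal E_g\ge c_0\int_{\mathcal C}X^{x_d}$ for all periodic sets as above. Let $n$ be a height function on $B_{3L}(z)$ whose derivatives of order at least two are $O(1/R)$. Assume that $L$ and $R/L$ are large, depending on $g$; the value $R=\infty$ is allowed. If $0\le\chi\in C_c^\infty(B_L(z))$ and $|\nabla^j\chi|\le\chi_0L^{-j}$ for $j\le k+2$, then
$$
E^n(\chi)\ge c\,c_0\int\chi X^n-C_g\,\chi_0\Big(\frac1{\sqrt L}+\frac LR\Big)\int_{B_{2L}(z)}X^n\,.
$$
\end{proposition}

\begin{proof}
Rotate so that $\nabla n(z)$ is vertical. Take $(n-n(z))/|\nabla n(z)|$ as the last coordinate and modify the first one so that volume is preserved. In these coordinates the Laplacian has a coefficient matrix $\mathsf a=1+O(L/R)$. By Lemma \ref{calibration} and a partition of unity we may replace $\mathsf a$ by $1$, and then $E(\chi)$ by $\int\chi(\xi)E(\eta_\xi)\,d\xi$. Both errors are admissible.

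Let $Q$ be a cube of side $\sqrt L$ and apply the hypothesis to $\Om^Q$. For $\xi\in Q$ at distance more than $C_g$ from $\partial Q$, the quantities $E(\eta_\xi)$ and $X^n(\xi)$ are the same for $\Om$ and $\Om^Q$. For the other $\xi$ we use Lemma \ref{calibration} and \eqref{fold}. This gives
$$
\int_QE(\eta_\xi)\,d\xi\ge c_0\int_QX^n-C_g\int_{\dist(\xi,\partial Q)\le C_g}X^n\,.
$$
Multiply by the value of $\chi$ at the center of $Q$ and average over all centers. The last term yields the factor $L^{-1/2}$, and $\chi$ varies by $O(\chi_0L^{-1/2})$ on each cube.
\end{proof}

\subsection{The loss for Lipschitz graphs}

From now on $B=B_R(0)$ with $R$ large, and $\Sigma=\partial B$. We use the coordinates $\omega=Rx/|x|\in\Sigma$ and $s=|x|^d/(dR^{d-1})$. In them $dx=ds\,d\omega$ and $B=\{s<s_0\}$, where $s_0=R/d$. Let $I$ be the range of $s$ on $\{R/9\le|x|\le9R\}$. A \emph{graph} is a set $G_\phi=\{s<\phi(\omega)\}$, where $\phi:\Sigma\to I$ has derivatives of every positive order bounded by fixed constants. For a function $h$ on $\Sigma$, let $h^{(\rho)}$ be its mollification at scale $\rho$ with a rotation invariant probability kernel.

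A \emph{$T$-atom} is a function $r$ of range $T$ such that, for some $\mu_0\in[\frac12,2]$,
$$
|r^{(j)}(E)|\le C_{j,N}\,T^j(1+T|E-\mu_0|)^{-N}\qquad\text{for all }j,N\,.
$$
The constants $C_{j,N}$ are fixed once and for all. We put $\beta=(\gamma+2)/2\in(2,\gamma)$. Let $p_\phi(\omega)$ be the gradient of $\Phi(\phi)=F_r(G_\phi)$ in $L^2(\Sigma)$. If $\phi\equiv s$ is constant, this gradient is a constant $p(s)$. We set $p_0=p(s_0)$.

\begin{lemma}\label{hessian}
Let $r$ be a $T$-atom, let $\eps>0$ and put $\Theta=T^\eps(1+T/R)$. For every graph,
$$
|\Phi''(\phi)[v,v']|\lesssim_\eps\Theta^2\|v\|_{H^1(\Sigma)}\|v'\|_{H^1(\Sigma)}\,.
$$
\end{lemma}

\begin{proof}
Let $G=G_\phi$, with eigenvalues $\lambda_j$ and eigenfunctions $u_j$, and let $\mathcal S=\{0<\phi-s<1\}$. Let $0\le\mu\le10$ and $1/T\le w\le1$. We first show that a normalized linear combination $u$ of eigenfunctions with $|\lambda_j-\mu|\le w$ satisfies
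\begin{equation}\label{cluster}
\|u\|^2_{H^k(\mathcal S)}\lesssim_\eps w\,\Theta\,.
\end{equation}
Put $y=(H_G-\mu)u$, so that $\|y\|_2\le w$. For real $u$, Rellich's identity reads
$$
\int_{\partial G}x\cdot\nu\,|\partial_\nu u|^2=-2\int y\,x\cdot\nabla u+d\mu\int u^2-(d-2)\int|\nabla u|^2\,.
$$
Since $x\cdot\nu\gtrsim R$, we get $\|\partial_\nu u\|_2^2\lesssim w+1/R$.

Extended by zero, $u$ solves a Helmholtz equation in $\R^d$ with the sources $y$ and $\partial_\nu u\,d\sigma$. In a ball of large fixed radius $K$ centered on $\partial G$, subtract a particular solution generated by the sources in this ball. The difference $\tilde u$ solves the homogeneous equation. On a ball of radius $c$ outside $G$ it is bounded by the sources.

Apply the three-ball inequality to the harmonic function $\tilde u(x)e^{\sqrt\mu\,t}$ in $\R^{d+1}$, with radii $c$, $C$ and $K/2$. The exponent of the smallest ball tends to one as $K\to\infty$. Summing over the balls with H\"older's inequality, we find that the squared $L^2$ norm of $u$ on $\mathcal S^+$ is
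$$
\lesssim_\eps(w+1/R)^{1-\eps}\le w\,\Theta\,.
$$
The same applies to $H_G^iu$, and elliptic regularity gives \eqref{cluster}.

Let $b_j=(1+T|\lambda_j-\mu_0|)^{-N}$ with $N$ large, and let $z_j=(|\lambda_j-\mu_0|+1/T)^{-1}$. We apply \eqref{cluster} on dyadic windows around $\mu_0$. For $\lambda_j>10$ we use the trivial bounds, namely heat kernel estimates in \eqref{sum1} and $z_j\lesssim1/\lambda_j$ in \eqref{sum2}. Since $\eps$ is arbitrary, a factor $\log T$ can be absorbed. We obtain
\begin{align}
\sum_jb_j\big(u_j(x)^2+|\nabla u_j(x)|^2\big)&\lesssim_\eps\Theta/T\qquad\text{for }x\in\mathcal S\,,\label{sum1}\\
\sum_jz_j\Big|\int_{\mathcal S}(y_0u_j+y_1\cdot\nabla u_j)\Big|^2&\lesssim_\eps\Theta\,(\|y_0\|_2^2+\|y_1\|_2^2)\,.\label{sum2}
\end{align}

Map $G$ onto $G_{\phi+tv}$ by $s\mapsto s+tv(\omega)\zeta(s-\phi(\omega))$, where $\zeta\in C_c^\infty(-1,1)$ and $\zeta(0)=1$. Pull the Laplacian back unitarily. The first and second $t$-derivatives $H',H''$ of its quadratic form are forms in $(u,\nabla u)$ with coefficients supported in $\mathcal S$. These coefficients are bounded by $C(|v|+|\nabla v|)$ and $C(|v|+|\nabla v|)^2$, respectively. Second order perturbation theory gives
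$$
\Phi''(\phi)[v,v]=\sum_jr'(\lambda_j)H''_{jj}+\sum_{i,j}\frac{r'(\lambda_i)-r'(\lambda_j)}{\lambda_i-\lambda_j}\,|H'_{ij}|^2\,.
$$
Here $|r'(\lambda_j)|\lesssim Tb_j$, and the divided difference is $O(T(b_iz_j+b_jz_i))$. By \eqref{sum1} the first sum is $O(\Theta\|v\|_{H^1}^2)$. By \eqref{sum2} and then \eqref{sum1}, the second is $O(\Theta^2\|v\|_{H^1}^2)$. Polarization completes the proof.
\end{proof}

\begin{proposition}\label{graph}
Let $r$ be a $T$-atom, let $h:\Sigma\to I$ be $C$-Lipschitz, and let $\phi=h^{(1)}$. With $\mathcal N^2=\|\nabla h\|_2^2+R^{-2}\|h-s_0\|_2^2$ one has
\begin{gather*}
\big|F_r(G_\phi)-F_r(B)-p_0(|G_\phi|-|B|)\big|\lesssim T^\beta\mathcal N^2\,,\\
\|p_\phi-p_0\|_2\lesssim T^\beta\mathcal N\,,\qquad|p_0-P_r|\lesssim T/R\,.
\end{gather*}
\end{proposition}

\begin{proof}
The counting function of the unit ball differs from its Weyl term by $O(\mu^{(d-1)/2})$ \cite{Se}. Hence $|J_{\tilde r}(B_\rho)|\lesssim\rho^{d-1}\int|\tilde r'(E)|E^{(d-1)/2}\,dE$ for Schwartz functions $\tilde r$. Applying $\rho\,\partial_\rho$ to $J_r(B_\rho)$ replaces $r$ by $-2Er'$. Therefore, on $I$,
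\begin{equation}\label{ballp}
|p(s)-P_r|\lesssim T/R\,,\qquad|p'(s)|\lesssim T^2/R^2\,.
\end{equation}

Let $\rho=\min\{T,cR\}$ and choose $\eps$ so that $\Theta^2\rho^2\lesssim T^\beta$. Cover $\Sigma$ with bounded overlap by caps $D$ of radius $\rho$, and let $D^*$ be a fixed multiple of $D$. If $T>cR$, we take $D^*=\Sigma$.

Since $r$ has range $T$, we may modify $\phi$ near and outside $\partial D^*$ so that it equals its mean over $D^*$ outside $D^*$, without changing $p_\phi$ on $D$. Lemma \ref{hessian}, the Poincar\'e inequality and \eqref{ballp} then give, for every graph and every $v$ supported in $D$,
\begin{equation}\label{grad}
\Big|\int(p_\phi-p(\phi))\,v\Big|\lesssim\Theta^2\rho\,\|\nabla\phi\|_{L^2(D^*)}\|v\|_{H^1}\,.
\end{equation}
With \eqref{ballp} this yields $\|p_\phi-p_0\|_{H^{-1}}\lesssim T^\beta\mathcal N$.

If $\ell$ is a rotation field on $\Sigma$ of length at most one, then $\ell p_\phi=\Phi''(\phi)[\ell\phi,\cdot\,]$ by rotation invariance. Thus $\|\ell p_\phi\|_{H^{-1}}\lesssim\Theta^2\|\nabla h\|_2$. The two $H^{-1}$ bounds together give the $L^2$ bound.

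The functional $\Psi(\phi)=\int_\Sigma\int_0^\phi p(s)\,ds\,d\omega-\Phi(\phi)$ vanishes on constants, and its gradient is $p(\phi)-p_\phi$. By \eqref{ballp} it remains to show that $|\Psi(h^{(1)})|\lesssim T^\beta\|\nabla h\|_2^2$. Since $\|h^{(1)}-h^{(\rho)}\|_{H^1}\lesssim\rho\|\nabla h\|_2$, \eqref{grad} allows us to replace $h^{(1)}$ by $h^{(\rho)}$.

We join a constant to $h^{(\rho)}$ by the graphs $\phi_t=(\min\{h,t\})^{(\rho)}$, $t\in I$. With a slightly larger cap $D^{**}$,
\begin{align*}
\|\partial_t\phi_t\|_{H^1(D)}&\lesssim\rho^{\frac{1-d}2}\,|D^{**}\cap\{h>t\}|\,,\\
\rho\,\|\nabla\phi_t\|_{L^2(D^*)}&\lesssim\rho^{\frac{1-d}2}\int_{D^{**}}(t-h)_+\,.
\end{align*}
We insert this into \eqref{grad} and integrate over $t$. The result is
$$
|\Psi(h^{(\rho)})|\lesssim\Theta^2\rho^{1-d}\sum_D\iint_{D^{**}\times D^{**}}(h(\omega)-h(\omega'))^2\,d\omega\,d\omega'\lesssim\Theta^2\rho^2\|\nabla h\|_2^2\,,
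$$
as required.
\end{proof}

\section{Proof of the main result}

Throughout this section $|\Om|=|B|$.

\subsection{Step 0}

We split $f$ into a dominant part and a part with a small coupling constant.

\begin{lemma}\label{split}
There is a $c_0>0$ such that for every $\eps>0$ there is a function $g$ of finite range with the following properties. It satisfies the hypothesis of Proposition \ref{local} with this $c_0$, and $|\sigma_g-\sigma_f|\lesssim\eps$. Moreover, $f-g=\int r_\iota\,d\mu(\iota)$, where $r_\iota$ is a $T_\iota$-atom and $\int T_\iota^\beta\,d\mu\le\eps$.
\end{lemma}

\begin{proof}
Let $f^\lambda(E)=(\lambda-E)_+^\gamma$ with $\lambda$ near one. The function $f^\lambda(\kappa^2)$ is smooth except for singularities of order $\gamma$ at $\pm\sqrt\lambda$. So its Littlewood--Paley piece $f^\lambda_T$ is $T^{-\gamma}$ times a $T$-atom, and $\partial_\lambda f_T^\lambda$ is $T^{1-\gamma}$ times a $T$-atom.

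Let $\bar f$ be a smooth average of the $f^\lambda$ over $|\lambda-1|\le w$. Since $\gamma>2$, we have $\bar f'''\le0$, and $\bar f'''\le-c$ on $[0,\frac12]$ uniformly in small $w$. So Proposition \ref{flat} applies to a fixed multiple of $\bar f$.

Put $g=\sum_{T\le M}\bar f_T$. Then $f-g$ is a superposition of atoms with
$$
\int T_\iota^\beta\,d\mu\lesssim\sum_TT^{\beta-\gamma}\min\{1,Tw\}+M^{\beta-\gamma}\,.
$$
We choose first $w$ small and then $M$ large. Since $\|\bar f-g\|\to0$ as $M\to\infty$, \eqref{flatupper} transfers the lower bound from $\bar f$ to $g$.
\end{proof}

We also record that, for every $T$-atom $r$ and every open set $O$ of finite measure,
\begin{equation}\label{Jatom}
|J_r(O)|\lesssim T^2\int_{\R^d}X^0(\xi;O)\,d\xi\,.
\end{equation}
Indeed, $J_r=\int r''(\mu)J_{(\mu-\cdot)_+}\,d\mu$, and $J_{(\mu-\cdot)_+}\ge0$ is the Berezin--Li--Yau inequality. Thus $|J_r|\lesssim T^2J_{(1+\cdot)^{-N}}$, and for large $N$ we can apply \eqref{Jsmooth}.

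\begin{remark}\label{failure}
Let $0<\gamma<2$ and let $\lambda$ be an eigenvalue of the unit ball with angular momentum one. Consider ellipsoids of the same volume with semi-axes $e^t,e^{-t},1,\dots,1$. The contribution to the Riesz mean of the eigenvalues that start below $\lambda$ is smooth and even in $t$, so it changes by $O(t^2)$. By Hadamard's formula, the first order perturbation on the eigenspace of $\lambda$ has a negative diagonal entry for $t>0$. Hence one of these eigenvalues drops below $\lambda-ct$, and the Riesz mean increases by at least $ct^\gamma-Ct^2$. This is positive for small $t$.
\end{remark}

\subsection{Step 1}

Here we show that sets which do almost as well as the ball are close to a ball in measure.

\begin{proposition}\label{close}
For every $\alpha>0$ there are $\alpha'>0$ and $R_0$ with the following property. If $R\ge R_0$ and $F_f(\Om)\ge F_f(B)-\alpha'R^{d-1}$, then $A[\Om]\le\alpha$.
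\end{proposition}

\begin{proof}
Take $g$ from Lemma \ref{split} with a small $\eps$. Apply Proposition \ref{local} with $n=\pm x_d$ to a partition of unity at a large scale. This gives $J_g(\Om)\ge c\int X^0$, with $c$ independent of $g$. By \eqref{Jatom}, $|J_f(\Om)-J_g(\Om)|\lesssim\eps\int X^0$. The hypothesis and \eqref{weyl} for the ball therefore imply
$$
\int X^0\lesssim R^{d-1}\,,\qquad J_g(\Om)\le\sigma_f|\partial B|+(\alpha'+C\eps+o(1))R^{d-1}\,,
$$
where $o(1)$ refers to $R\to\infty$.

Let $\chi$ be a radial mollifier at scale $L=R^{3/4}$ and put $u=\chi*\1_\Om$. For each $z$ apply Proposition \ref{local} and \eqref{qflat} to $\chi(\cdot-z)$ and $n=e\cdot x$, where $e\cdot\nabla u(z)=-|\nabla u(z)|$. Integration over $z$ gives
$$
J_g(\Om)\ge\sigma_g\int|\nabla u|-C_g\big(L^{-2}R^d+L^{-1/2}R^{d-1}\big)\,.
$$
Hence $\int|\nabla u|\le(1+C\alpha'+C\eps+o(1))|\partial B|$.

By \eqref{poin}, $\|u-\1_\Om\|_1\lesssim LR^{d-1}$. By the coarea formula there is a $t\in(\eps,1-\eps)$ for which $\{u>t\}$ has perimeter at most $(1+C\alpha'+C\eps+o(1))|\partial B|$. This set differs from $\Om$ by a set of measure $o(R^d)$. The quantitative isoperimetric inequality \cite{FMP} bounds $A^2$ by a constant times the relative excess of perimeter over the ball of the same volume. So $A[\Om]^2\lesssim\alpha'+\eps+o(1)$, and $\eps$ was arbitrary.
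\end{proof}

\subsection{Step 2}

This step bounds the loss on a single dyadic scale, for an arbitrary open set. We first define the distance in which loss and gain will be measured. Let $\cA=\{R/8<|x|<8R\}$. For $n=s$, or a small perturbation of it, let
$$
\cX^n=\int_\cA X^n+\int_{\R^d\setminus\cA}X^0\,,\qquad
W^n=\frac1R\int_{\Om\sd\{n<s_0\}}\min\Big\{\frac{|n-s_0|}R,1\Big\}\,dx\,,
$$
and put $\cD=\cX^s+W^s$. By the bathtub principle,
\begin{equation}\label{bathtub}
|\Om\sd\{n<s_0\}|^2\lesssim R^{d+1}W^n\,.
\end{equation}

\begin{proposition}\label{loss}
For every $T$-atom $r$ one has $|F_r(\Om)-F_r(B)|\lesssim T^\beta\cD$.
\end{proposition}

\begin{proof}
\emph{A graph.} Regard $\cD$ as an integral over $\R^d$. Let $e_\rho(\omega)$ be the part of it that comes from points with $R/10<|x|<10R$ lying over the cap of radius $\rho$ around $\omega$. Fix a large constant $C_0$ and put $e=e_{C_0}$, so that $\int e\lesssim\cD$. Call $\omega$ good if $e_\rho(\omega)\le c\rho^{d-1}$ for all $\rho\ge C_0$, with a small $c$. By Vitali's lemma, any neighborhood of fixed radius of the set of bad directions has measure $\lesssim\cD$.

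Let $h_0(\omega)=\min I+|\{s\in I:(s,\omega)\in\Om\}|$ and $h_1=h_0^{(1)}$. The gradient of $h_1$ is bounded by the integral of $X^0$ over a column. By Lemma \ref{column}, $|\nabla h_1|\lesssim1+e$ everywhere, and $|\nabla h_1|\lesssim\sqrt e$ in good directions. The maximal function of $|\nabla h_1|$ is thus bounded on the good set, so $h_1$ is $C$-Lipschitz there.

Extend $h_1$ from the good set to a $C$-Lipschitz function $h:\Sigma\to I$, taking $h=s_0$ if the good set is empty. Since $R^{-2}\|h_0-s_0\|_2^2\lesssim W^s$, the quantity in Proposition \ref{graph} satisfies $\mathcal N^2\lesssim\cD$.

Let $\phi=h^{(1)}$ and $G=G_\phi$. Let $\delta$ be a profile for $G$ which equals $\tanh(\phi-s)$ on $\{R/10<|x|<10R\}$. Consider a direction $\omega$ at distance at least $C$ from the bad set. The height $h_\omega$ provided by Lemma \ref{column} lies well inside $I$, because the contribution of the column to $W^s$ is small. Near $\omega$ we therefore have $|\phi-h_\omega|+|\nabla\phi|\lesssim\sqrt{e(\omega)}$. By \eqref{Xprop}, the integral of $X_{10}(\delta,\cdot)$ over all these columns is $\lesssim\cD$.

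\emph{A competitor.} The excess of $\Om$ relative to $G$ may still be much larger than $\cD$, since $\Om\sd G$ may contain bulky pieces. We remove them. With a small constant $c$ let
\begin{gather*}
Y_0=\{\xi:X_{10}(\delta,\xi)\le c\}\,,\\
Y_\pm=\{\xi:X_{10}(\pm1,\xi)\le c\ \text{and}\ \pm\delta<0\text{ in }B_{10}(\xi)\}\,.
\end{gather*}
These three sets have mutual distances at least $10$. Let $y(\xi)$ be $X_{10}(\delta,\xi)$ on $Y_0$, $X_{10}(\pm1,\xi)$ on $Y_\pm$, and $1$ elsewhere. Then, at every point,
$$
y\lesssim X_{10}(\delta,\cdot)\qquad\text{and}\qquad y\lesssim\min_\pm X_{10}(\pm1,\cdot)+\1_{\{\dist(\cdot,\partial G)\le20\}}\,.
$$
We use the first bound on the columns just considered. We use the second on the remaining columns, together with the first part of Lemma \ref{column}, and also where $s\notin I$. This gives $\int y\lesssim\cD$.

Let $U$ be the interior of the union of the closed lattice cubes of diameter one that meet the $2$-neighborhood of $Y_+\cup Y_-$. Then $y=1$ within distance one of $\partial U$, so $\partial U$ consists of $O(\cD)$ faces. Since $|U|\lesssim R^d$, the isoperimetric inequality gives $|U|\lesssim R\,\cD$. Our competitor is
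$$
\Om'=(\Om\setminus\bar U)\cup(G\cap U)\,.
$$
By construction,
\begin{equation}\label{comp}
\int X(\delta,\xi;\Om')\,d\xi+\int X^0(\xi;\Om\cap U)\,d\xi+\int X^0(\xi;G\cap U)\,d\xi\lesssim\cD\,.
\end{equation}

\emph{From $\Om$ to $\Om'$.} Write $r(E)=\varrho((1+E)^{-m})$. Then $|\varrho'(t)|\lesssim Tt$ and $|\varrho''|\lesssim T^2$ on $[0,1]$. Removing $\partial U$ raises all eigenvalues, so
$$
|F_r(\Om)-F_r(\Om\setminus\partial U)|\lesssim T\,\Tr(S_\Om-S_{\Om\setminus\partial U})\,.
$$
The trace is at most the mass of the Brownian loops that meet $\partial U$, with durations weighted by $t^{m-1}e^{-t}$. Each face contributes a bounded amount, so the trace is $O(\cD)$. The functional $F_r$ is additive on disjoint open sets. Hence \eqref{Jatom} and \eqref{comp} give
\begin{equation}\label{l1}
F_r(\Om)-F_r(\Om')=p_0(|\Om|-|\Om'|)+O(T^2\cD)\,.
\end{equation}
Here we replaced $P_r$ by $p_0$, which costs $O(T|U|/R)$.

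\emph{From $\Om'$ to $G$.} Expanding in the eigenbases of $S_{\Om'}$ and $S_G$ and using Taylor's formula, one finds
$$
\big|\Tr\varrho(S_{\Om'})-\Tr\varrho(S_G)-\Tr\varrho'(S_G)(S_{\Om'}-S_G)\big|\le\tfrac12\|\varrho''\|_\infty\|S_{\Om'}-S_G\|^2_{\mathfrak S_2}\,.
$$
We apply Lemma \ref{expansion} with $K'=S_G^{1/2}$ and $K=S_G^{-1/2}\varrho'(S_G)$. By \eqref{comp},
$$
F_r(\Om')-F_r(G)=\int(\1_{\Om'}-\1_G)\,q+O(T^2\cD)\,,\qquad\|q\|_{C^1}\lesssim T\,.
$$
The same expansion holds for smooth perturbations of $G$, so $q=p_\phi$ on $\partial G$. The function $v(\omega)=\int_{|s-\phi|<1}(\1_{\Om'}-\1_G)\,ds$ satisfies $\|v\|_2^2\lesssim\int_{\Om'\sd G}|\delta|\lesssim\cD$. Therefore
\begin{equation}\label{l2}
F_r(\Om')-F_r(G)=p_0(|\Om'|-|G|)+\int_\Sigma(p_\phi-p_0)\,v+O(T^2\cD)\,.
\end{equation}
By Proposition \ref{graph} the integral is $O(T^\beta\cD)$.

We add \eqref{l1}, \eqref{l2} and the first estimate of Proposition \ref{graph}. The volume terms cancel because $|\Om|=|B|$.
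\end{proof}

\subsection{Step 3}

It remains to establish the gain and to compare it with the loss. It is essential that the constant in the gain does not depend on $g$.

\begin{proposition}\label{gain}
There is a $c_1>0$ with the following property. Let $g$ be as in Lemma \ref{split}, with $\eps$ small. Then there are $\alpha_g>0$ and $R_g<\infty$ such that
$$
F_g(B)-F_g(\Om)\ge c_1\cD
$$
whenever $R\ge R_g$, $|\Om\sd B|\le\alpha_gR^d$ and $\int_\Om x/|x|\,dx=0$.
\end{proposition}

\begin{proof}
We choose, in this order and depending on $g$, a large $L$, a small $\vartheta$ and a large integer $\ell_0$. By $o(1)$ we denote quantities that are small when, afterwards, $\alpha_g$ is taken small and $R_g$ large.

Let $R\psi(\omega/R)$ be the projection of $\int_0^\infty(\1_\Om-\1_B)(s,\omega)\,ds$ onto spherical harmonics of degree at most $\ell_0$. Then $\psi$ has no components of degree $0$ or $1$, and it is $o(1)$ in any fixed $C^j$ norm. Put $n=s-R\psi(x/|x|)$ and $G=\{n<s_0\}$. By construction,
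\begin{equation}\label{orth}
\int(\1_\Om-\1_G)\,Y(x/|x|)\,dx=0\qquad\text{for all harmonics }Y\text{ of degree}\le\ell_0\,.
\end{equation}

\emph{A Poincar\'e inequality.} We claim that
\begin{equation}\label{high}
W^n\lesssim\vartheta\,\cX^n\,.
\end{equation}
Let $v_1(\omega)$ and $v_2(\omega)$ be the integrals of $\1_\Om-\1_G$ along the ray, taken over $\{|n-s_0|<\vartheta R\}$ and over its complement, respectively. Let $m_2$ be the measure of the part of $\Om\sd G$ in this complement.

Cover the complement by the middle parts of boxes of size $\sim\vartheta R$ that do not meet $\partial G$. Away from $\cA$ we use cubes. In each of them $\Om\sd G$ occupies a fraction $o(1)$. So the height in Lemma \ref{poincare} is close to the top or the bottom of the box, and \eqref{poin} gives $m_2\lesssim\vartheta R\,\cX^n$.

Next let $W_1=R^{-2}\int_{\Om\sd G}|n-s_0|\1_{\{|n-s_0|<\vartheta R\}}$. Cover $\Sigma$ with bounded overlap by caps $D$ of radius $\vartheta R$. For the box $D\times\{|n-s_0|<\vartheta R\}$ the height in Lemma \ref{poincare} is $s_0+\langle v_1\rangle_D$, where the brackets denote the mean. Hence
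$$
W_1\lesssim\vartheta^2\cX^n+R^{-2}\sum_D|D|\,\langle v_1\rangle_D^2\,.
$$
After scaling to the unit sphere, the last sum is a fixed quadratic form of finite rank. For large $\ell_0$ it has norm at most $\vartheta$ on harmonics of degree above $\ell_0$. By \eqref{orth}, the lower harmonics of $v_1$ are those of $-v_2$. So the sum is $\lesssim\vartheta\|v_1\|_2^2+C_{\ell_0}R^{1-d}m_2^2$. Since $\|v_1\|_2^2\lesssim R^2W_1$, $m_2=o(1)R^d$ and $W^n\le W_1+m_2/R$, we obtain \eqref{high}.

\emph{Calibration.} Let $0\le\theta\le1$ be a fixed smooth function of $|x|/R$, equal to one on $\{R/2\le|x|\le2R\}$ and supported in $\{R/4\le|x|\le4R\}$. Put
$$
\pi=q^n_\theta+\tfrac12\big(q^{x_d}_{1-\theta}+q^{-x_d}_{1-\theta}\big)\,.
$$
Then $F_g(G)=\int_G\pi$, because $G$ is one of the sets $V_h$ and $\partial G$ is far from the support of $1-\theta$.

Decompose $\theta$ and $1-\theta$ with a partition of unity at scale $L$ and apply Proposition \ref{local}. For the pieces of $1-\theta$ we may take $\chi_0\lesssim1-\theta+L/R$. Near the support of $1-\theta$ we have $\int X^0\lesssim\cX^n+RW^n$, by \eqref{upgrade}. For $L$ large the errors are therefore absorbed, up to a multiple of $W^n$. We get
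\begin{equation}\label{cal}
F_g(G)-F_g(\Om)\ge c\,\cX^n-C_{g,L}W^n-\int(\1_\Om-\1_G)\,\pi\,dx\,,
\end{equation}
with $c$ independent of $g$.

\emph{The function $\pi$.} Write the level surface of $n$ through $x$ as a graph over its tangent plane, and flatten it by a shear. By Lemma \ref{calibration}, $q_1^n(x)$ is a smooth, rotation invariant function of this graph on a ball of radius $C_g$. The graph depends smoothly on $(x/R,\psi,1/R)$ up to $1/R=0$, where it is flat. Its term of first order in $1/R$ is the second fundamental form. Consequently,
$$
q_1^n(x)=P_g-R^{-1}\big(\sigma\,\mathcal K(x/R,\psi)+O_{g,\ell_0}(1/R)\big)\,.
$$
Here $\mathcal K$ is the sum of the principal curvatures of the rescaled level surface, and the error bound holds in $C^2$ with respect to $(x/R,\psi)$. Integrating this formula for $\psi=0$ over the radius and comparing with \eqref{weyl}, we see that $\sigma=\sigma_g$.

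It follows that $\pi=P_g+O_g(1/R)$ everywhere. On $\partial G$ we have $\mathcal K=d-1+Y+o(1)\|\psi\|_2$ with $Y=-\Delta\psi-(d-1)\psi$. Thus, with a constant $\pi_0$,
\begin{equation}\label{piexp}
R(\pi_0-\pi)=\sigma_gY+o(1)\|\psi\|_2+O_g\big(\min\{|n-s_0|/R,1\}\big)\,.
\end{equation}
By \eqref{orth}, neither $\pi_0$ nor $Y$ contributes to the integral in \eqref{cal}. By \eqref{bathtub}, this integral is at most $C_gW^n+o(1)R^{d-1}\|\psi\|_2^2$.

Using \eqref{piexp} with $t\psi$ in place of $\psi$ and integrating the first variation over $0\le t\le1$, we also get
$$
F_g(B)-F_g(G)=R^{d-1}\Big(\frac{\sigma_g}2\int Y\psi+o(1)\|\psi\|_2^2\Big)\ge cR^{d-1}\|\psi\|_{H^1}^2\,.
$$
The last inequality holds because $\psi$ contains only degrees at least two and $\sigma_g\ge\sigma_f/2$.

We now choose $\vartheta$ so small that \eqref{high} absorbs all multiples of $W^n$. This gives
\begin{equation}\label{almost}
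F_g(B)-F_g(\Om)\gtrsim\cX^n+W^n+R^{d-1}\|\psi\|_{H^1}^2\,.
\end{equation}

\emph{Return to the spheres.} Integration along rays gives $W^s\lesssim W^n+R^{d-1}\|\psi\|_2^2$.

For $\xi\in\cA$, consider the level surface of $n$ that is optimal for the excess in $B_2(\xi)$. If it misses $B_{3/2}(\xi)$, then $X^s(\xi)$ is bounded by a multiple of this excess. Otherwise we replace it by a sphere. By \eqref{Xprop} this costs the local supremum of $|\nabla\psi|^2$, and in this case a local integral of $X^0$ is $\gtrsim1$. Thus $X^s$ is bounded by a local integral of $X^n+(\sup_{\rm loc}|\nabla\psi|^2)X^0$. By Lemma \ref{column},
$$
\cX^s\lesssim\cX^n+R^{d-1}\|\psi\|_{H^1}^2+o(1)\,\cX^s\,.
$$
Since $\cX^s$ is finite, the right side of \eqref{almost} is $\gtrsim\cD$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{split} and Proposition \ref{loss},
$$
|F_{f-g}(\Om)-F_{f-g}(B)|\le C\eps\,\cD\,.
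$$
Fix $\eps$ so small that Proposition \ref{gain} applies and $C\eps\le c_1/2$. This determines $g$, $\alpha_g$ and $R_g$. Let $\alpha'$ be given by Proposition \ref{close}, with $\alpha$ a small multiple of $\alpha_g$, and let $R$ be large.

If $F_f(\Om)<F_f(B)-\alpha'R^{d-1}$, the theorem holds because $A[\Om]\le2$. Otherwise, after a translation, $|\Om\sd B|\lesssim\alpha R^d$. The field $a\mapsto\int_\Om\frac{x-a}{|x-a|}\,dx$ differs from the corresponding field of $B$ by at most $|\Om\sd B|$. It therefore points inwards on the sphere $|a|=C\alpha R$, and by Brouwer's theorem it has a zero inside. After moving this zero to the origin we can apply Proposition \ref{gain}. With \eqref{bathtub} we conclude that
$$
F_f(B)-F_f(\Om)\ge\tfrac12c_1\cD\gtrsim R^{d-1}A[\Om]^2\,.
$$
By scaling, this is the inequality in the theorem.

If the traces are equal, then $\cD=0$. By \eqref{upgrade} the excess of $\Om$ relative to a profile of $B$ vanishes, and Lemma \ref{expansion} gives $S_\Om=S_B$. Hence $H^1_0(\Om)=H^1_0(B)$, which means that $\Om\sd B$ has capacity zero.
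\end{proof}

\end{document}
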